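\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}

\title[Moduli of continuity for Lyapunov exponents]{Moduli of continuity for the Lyapunov exponents of analytic co-cycles with one and several frequencies}
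\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study analytic matrix co-cycles over a Diophantine shift of $\T^\nu$ near a co-cycle with one gap $\la_p>\la_{p+1}$ in its Lyapunov spectrum. For $\nu=1$ we prove that $\la_1+\dots+\la_p$ is H\"older continuous with an explicit exponent that does not depend on the gap. For $\nu\ge2$ we obtain the modulus of continuity $\exp(-|\log\delta|^\sigma)$ for every $\sigma<2/(\nu+1)$. In the opposite direction, H\"older continuity fails for every $\nu\ge2$, even for invertible co-cycles with distinct exponents, and among all analytic co-cycles no $\sigma>3/(\nu+1)$ is possible. The main new ingredient is a count, with the optimal exponent, of the visits of an orbit to a thin neighborhood of an algebraic hypersurface.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\T^\nu=\R^\nu/\Z^\nu$, let $x\mapsto x+\om$ be an ergodic shift, and let $A:\T^\nu\to\Mat(d,\C)$ be continuous. Iterating the co-cycle $(x,v)\mapsto(x+\om,A(x)v)$ produces the matrices
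\[
A^{(n)}_x:=A(x+(n-1)\om)\cdots A(x+\om)A(x).
\]
The {\em Lyapunov exponents} $\la_1\ge\dots\ge\la_d\ge-\infty$ are the almost sure exponential growth rates of their singular values. Thus
\[
\Sigma_p(A):=\la_1(A)+\dots+\la_p(A)=\inf_{n\ge1}\frac1n\int_{\T^\nu}\log\|\Lambda^pA^{(n)}_x\|\,dx,
\]
and the infimum is also the limit. We put $\la_{d+1}=-\infty$.

Suppose that $A$ is analytic and $\om$ is Diophantine. For Schr\"odinger co-cycles with $\la_1>0$, Goldstein and Schlag \cite{GS} proved that $\la_1$ is H\"older in the energy if $\nu=1$. For $\nu\ge2$ they obtained the modulus of continuity
\begin{equation}\label{weak}
C\exp(-c|\log\delta|^\sigma)\qquad\text{for some }\sigma>0 .
\end{equation}
Schlag \cite{S} extended both statements to $GL(d)$ co-cycles with distinct exponents. Duarte and Klein \cite{DK1,DKbook} showed that the single gap $\la_p>\la_{p+1}$ suffices for $\Sigma_p$, and in \cite{DK2} they proved \eqref{weak}, with an unspecified $\sigma$, without any invertibility assumption. See also Powell \cite{P} for $2\times2$ co-cycles, and Avila, Jitomirskaya and Sadel \cite{AJS} for continuity at all irrational $\om$ when $\nu=1$.

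Two questions are raised in \cite{S}. The first is how the H\"older exponent behaves for $d>2$ as the gap closes. The second is whether the weaker results for $\nu\ge2$ can be improved, and in particular whether an exponential large deviation estimate holds there. This paper addresses both.

\section{Statement of the main results}\label{sec:results}

Fix $\rho>0$. Let $\cA$ be the Banach space of $\Z^\nu$-periodic $\Mat(d,\C)$-valued functions which are continuous on $\{z\in\C^\nu:\max_j|\mathrm{Im}\,z_j|\le\rho\}$ and holomorphic in its interior, with the supremum norm $\|\cdot\|_\rho$. We write $\|\cdot\|_0$ for the supremum over $\T^\nu$. Throughout the paper we assume that for every $\eps>0$
\begin{equation}\label{Dio}
\|k\cdot\om\|\ge c(\om,\eps)\,|k|^{-\nu-\eps}\qquad\forall\;k\in\Z^\nu\setminus\{0\}.
\end{equation}
This holds for almost every $\om$. For $\nu=1$ it is weaker than the condition used in \cite{S}.

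If $\nu=1$ and $\Sigma_p(A)>-\infty$, then $y\mapsto\Sigma_p(A(\cdot+iy))$ is finite and convex on $(-\rho,\rho)$. We denote the jump of its derivative at $y=0$ by $2\pi\fm_p(A)$. In other words, $\fm_p$ is the jump of Avila's acceleration \cite{Av,AJS}. By convexity,
\begin{equation}\label{mbound}
0\le\fm_p(A)\le\frac{p\log\|A\|_\rho-\Sigma_p(A)}{\pi\rho}.
\end{equation}

\begin{thm}\label{thm:main}
Let $A_0\in\cA$ satisfy $\la_p(A_0)>\la_{p+1}(A_0)$ for some $1\le p\le d$.
\begin{enumerate}
\item[(i)] Let $\nu=1$, and let $0<\alpha<1$ satisfy $\alpha\,\fm_p(A_0)<1$. Then for all $A,B$ in a neighborhood of $A_0$ in $\cA$,
\[
|\Sigma_p(A)-\Sigma_p(B)|\le C\|A-B\|_0^\alpha .
\]
\item[(ii)] Let $\nu\ge2$ and $0<\sigma<\frac2{\nu+1}$. Then for all $A,B$ in a neighborhood of $A_0$ in $\cA$,
\[
|\Sigma_p(A)-\Sigma_p(B)|\le\exp\big(-\big|\log\|A-B\|_0\big|^\sigma\big).
\]
\end{enumerate}
\end{thm}

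Part (i) contains \cite[Theorem 1]{S}. Indeed, a family $A(x,E)$ as considered there depends continuously on $E$ in the norm of a slightly narrower strip, and $\la_p=\Sigma_p-\Sigma_{p-1}$. The gap does not appear in \eqref{mbound}, so the H\"older exponent does not deteriorate as the gap closes. Only the constant and the neighborhood may do so.

Our second theorem shows that the difference between (i) and (ii) is not due to the method.

\begin{thm}\label{thm:counter}
Let $\nu\ge2$, and let $\om$ be any vector satisfying \eqref{Dio}.
\begin{enumerate}
\item[(i)] There are a real-analytic $f:\T^\nu\to\R$ with an entire extension, and $c>0$, such that
\[
A_t(x)=\begin{pmatrix}f(x)^2&t\\t&c\end{pmatrix}
\]
has $\la_1(A_0)>\la_2(A_0)$, but $t\mapsto\la_1(A_t)$ is not H\"older continuous at $t=0$. Moreover,
\[
\limsup_{t\to0+}\;|\la_1(A_t)-\la_1(A_0)|\exp(|\log t|^\sigma)=\infty\qquad\forall\;\sigma>\frac3{\nu+1}.
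\]
\item[(ii)] There are a compact metric space $\cE$ and a Lipschitz map $E\mapsto A(\cdot,E)\in\cA$, with $A(x,E)\in GL(4,\R)$ on $\T^\nu\times\cE$, such that the four exponents are distinct at every $E\in\cE$, but $\la_1$ is not H\"older continuous on $\cE$ with any exponent.
\end{enumerate}
\end{thm}

Thus \cite[Theorem 1]{S} becomes false if $\T$ is replaced by $\T^2$. Furthermore, the supremum $\sigma_\nu$ of all $\sigma$ for which the conclusion of Theorem~\ref{thm:main}(ii) always holds satisfies
\begin{equation}\label{range}
\frac2{\nu+1}\le\sigma_\nu\le\frac3{\nu+1}.
\end{equation}
We add three remarks on earlier work and on the scope of these results.

\begin{itemize}
\item The closest precedent for Theorem~\ref{thm:main}(i) is the work of Han and Schlag \cite{HS} on Schr\"odinger operators, which builds on \cite{GS2}. There $\fm_1$ is twice the acceleration, and the integrated density of states is H\"older in the energy with any exponent below $1/\fm_1$. The examples of Ye and You \cite{YY}, together with the Thouless formula, show that no $\alpha>1/\fm_p$ is admissible in general. What is new in (i) is that the co-cycle and the perturbation are arbitrary.

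\item Theorem~\ref{thm:main}(ii) rests on Proposition~\ref{prop:count}, which bounds the number of visits of an orbit of length $N$ to a thin neighborhood of an algebraic hypersurface by $N^{\frac{\nu-1}{\nu+1}+\eps}$. Liu, Powell, Tang, Wang, Zhang and Zhou \cite{L+} proved the upper bound $N^{\frac{\nu-1}{\nu}+\eps}$, and found hyperplanes with $N^{\frac{\nu-1}{\nu+1}-\eps}$ visits for almost every $\om$. So our exponent is optimal. Their upper bound would give $\sigma<1/\nu$ in our argument, whereas the proof of Theorem~\ref{thm:counter}(ii) needs some $\sigma>1/\nu$.

\item We do not determine $\sigma_\nu$ exactly, and the upper bound in \eqref{range} uses a co-cycle which is not everywhere invertible. Nor do we decide whether the exponent of a multi-frequency Schr\"odinger co-cycle is H\"older in the energy. We do show that the exponential large deviation estimate cannot hold locally uniformly among $SL(2,\R)$ co-cycles with $\la_1>0$, see \eqref{dip}.
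\end{itemize}

Section~\ref{sec:AP} collects the known tools, and Section~\ref{sec:count} contains the counting argument. The large deviation estimates are derived in Section~\ref{sec:LDT}. Theorems~\ref{thm:main} and~\ref{thm:counter} are proved in Sections~\ref{sec:proof} and~\ref{sec:counter}, respectively.

\section{The Avalanche Principle and other tools}\label{sec:AP}

The Avalanche Principle (AP) originates in \cite{GS}. We use the version in \cite[Lemma 1]{S}, see also \cite{DKbook}. It is stated there for invertible matrices. The hypotheses below are open conditions, so the general case follows by approximation.

\begin{lem}\label{lem:AP}
There is an absolute constant $C$ with the following property. Let $g_1,\dots,g_k\in\Mat(d,\C)$ and $\mu\ge Ck^2$ satisfy
\[
\|g_j\|^2>\mu\|\Lambda^2g_j\|\quad(j\le k),\qquad
\varrho_j:=\frac{\|g_{j+1}g_j\|}{\|g_{j+1}\|\,\|g_j\|}>\mu^{-1/4}\quad(j<k).
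\]
Then
\begin{equation}\label{AP}
\Big|\log\|g_k\cdots g_1\|-\sum_{j=1}^k\log\|g_j\|-\sum_{j=1}^{k-1}\log\varrho_j\Big|\le\frac{Ck}{\sqrt\mu}.
\end{equation}
\end{lem}

We also need a standard form of Cartan's estimate.

\begin{lem}\label{lem:Cartan}
Let $D\subset\R^\nu$ be the ball with center $x_*$ and radius $r$. Let $u$ be plurisubharmonic on the $\theta r$-neighborhood of $D$ in $\C^\nu$, and suppose that $u(x_*)>-\infty$ and $u\le u(x_*)+H$ there. Then for all $t>0$
\[
|\{x\in D: u(x)<u(x_*)-t\}|\le Cr^\nu e^{-ct/H},
\]
where $c,C>0$ depend only on $\nu$ and $\theta$.
\end{lem}

\begin{proof}
By scaling, $r=H=1$. If $\nu=1$, then near $D$ the function $u-u(x_*)$ is a bounded harmonic function plus the logarithmic potential of a measure of bounded mass. The claim is then Cartan's estimate for potentials, see \cite[Section 2]{GS2}. In general, apply this on each real line through $x_*$ and integrate in polar coordinates.
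\end{proof}

Next we recall the uniform upper bound, cf.\ \cite{F}. If $A_0$ is continuous and $\gamma>\la_1(A_0)$, then
\begin{equation}\label{UB}
\|A^{(n)}_x\|\le Ce^{\gamma n}\qquad\forall\;n\ge0,\ x\in\T^\nu,
\end{equation}
uniformly for $\|A-A_0\|_0$ small. To see this, pick $q\ge1$ and $\tau>0$ with $\int\log(\tau+\|(A_0)^{(q)}_x\|)\,dx<\gamma q$. The integrand is continuous and dominates $\log\|A^{(q)}_x\|$ for $A$ near $A_0$, and the shift by $q\om$ is uniquely ergodic.

Put $L_n(A):=\frac1n\int\log\|A^{(n)}_x\|\,dx\ge\la_1(A)$. Our starting point is the following result of Duarte and Klein \cite[Theorems 1.1 and 1.2]{DK2}.

\begin{lem}\label{lem:DK}
Each $\la_j:\cA\to[-\infty,\infty)$ is continuous. If $\la_1(A_0)>\la_2(A_0)$, then there are $a,b\in(0,1)$ such that for all $A$ near $A_0$ and all $n\ge n_0(A_0,\om)$
\[
\big|\big\{x\in\T^\nu:\big|n^{-1}\log\|A^{(n)}_x\|-L_n(A)\big|>n^{-a}\big\}\big|<\exp(-n^b).
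\]
\end{lem}

The co-cycles in \cite{DK2} are real on $\T^\nu$. For complex $A$, apply their results to the realification $A_\R$, which acts on $\R^{2d}$, and to $\Lambda^2A_\R$. The iterates of the latter have norm $\|A^{(n)}_x\|^2$, and its first two exponents are $2\la_1$ and $\la_1+\la_2$.

Finally, by the transference theorems \cite[Chapter V]{Ca}, condition \eqref{Dio} implies for every $\eps>0$ that
\begin{gather}
\|q\om\|:=\dist(q\om,\Z^\nu)\ge c\,|q|^{-\frac1\nu-\eps}\qquad\forall\;q\in\Z\setminus\{0\},\label{sep}\\
\text{any $J$ consecutive points of an orbit are $CJ^{-\frac1\nu+\eps}$-dense in $\T^\nu$.}\label{dense}
\end{gather}

\section{Visits to an algebraic hypersurface}\label{sec:count}

We write $\{y\}\in[0,1)^\nu$ for the fractional part of $y\in\R^\nu$.

\begin{prop}\label{prop:count}
Let $\nu\ge2$ and $\eps>0$. There is $C_0=C_0(\om,\eps)$ such that for every $N\ge C_0$, every nonzero real polynomial $P$ on $\R^\nu$ of degree at most $B$, where $B\ge2$, and every $x\in[0,1)^\nu$,
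\[
\#\big\{0\le j<N:\dist\big(\{x+j\om\},P^{-1}(0)\big)\le N^{-C_0}\big\}\le B^{C_0}N^{\frac{\nu-1}{\nu+1}+\eps}.
\]
\end{prop}

The idea is to keep time as a coordinate. The visits then become lattice points in $\R^{\nu+1}$ near a cylinder over $P^{-1}(0)$. The determinant method of Bombieri and Pila \cite{BP}, combined with smooth parametrizations as in Pila and Wilkie \cite{PW}, places them on a few hypersurfaces defined over $\Z$. The Diophantine condition makes these hypersurfaces transverse to the cylinder, and this gains one dimension.

We use the Yomdin--Gromov lemma in the form proved by Binyamini and Novikov \cite[Theorem 1]{BN}. Let $X\subset[-1,2]^s$ be a semi-algebraic set of dimension at most $e$, defined by polynomials whose degrees sum to at most $B\ge2$, and let $r\ge1$. Then $X$ is covered by the images of at most $C(s,r)B^{C(s)}$ maps $(0,1)^e\to X$ of $C^r$ norm at most $C(s,r)$.

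\begin{proof}[Proof of Proposition~\ref{prop:count}]
All constants below depend only on $\om$ and $\eps$, and $C_0$ is chosen last. Let $Z=P^{-1}(0)\cap[-1,2]^\nu$, so that $\dim Z\le\nu-1$. Define an affine map of $\R\times\R^\nu$ by
\[
\Phi(t,m):=(t/N,\;x+t\om-m).
\]
For each $j$ that we count, choose $\xi_j=(j,m_j)\in\Z^{\nu+1}$ with $\Phi(\xi_j)=(j/N,\{x+j\om\})$, and $z_j\in Z$ within $N^{-C_0}$ of $\{x+j\om\}$. Note that $|\xi_j|\le CN$. If $q=|j-j'|\ne0$, then
\begin{equation}\label{latsep}
|\Phi(\xi_j)-\Phi(\xi_{j'})|\ge\max(q/N,\|q\om\|)\ge cN^{-\frac1{\nu+1}-\eps}.
\end{equation}
This is clear if $q\ge N^{\nu/(\nu+1)}$, and follows from \eqref{sep} otherwise.

\smallskip
{\em Step 1: auxiliary hypersurfaces.} There are $W=\binom{D+\nu+1}{\nu+1}$ monomials of degree at most $D$ in $\nu+1$ variables. Put $r=\lceil4D/\eps\rceil$ and fix $D$ so large that $r^\nu\le W/2$. Cover $Z$ by $CB^C$ charts $\phi$ of bounded $C^r$ norm. Then the maps $\psi(t,u)=(t,\phi(u))$ cover $[0,1]\times Z$. Cut the $\nu$-dimensional domain of each $\psi$ into $CN^{\nu\eps}$ cubes of side at most $N^{-\eps}$, and assign to each $j$ a cube whose image contains $(j/N,z_j)$. This divides the indices into at most $CB^CN^{\nu\eps}$ groups.

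Take $W$ indices $j$ from one group, and consider the $W\times W$ determinants
\[
\Delta=\det\big(\xi_j^{\,\beta}\big)_{j,\,|\beta|\le D}\in\Z,\qquad
\Delta'=\det\big(\Phi(\xi_j)^\beta\big)_{j,\,|\beta|\le D}.
\]
For $\beta=(\beta_0,\beta')$, the polynomial $\Phi(t,m)^\beta$ equals $\pm N^{-\beta_0}t^{\beta_0}m^{\beta'}$ plus terms of total degree at most $D$ and of lower degree in $m$. Hence $|\Delta'|\ge N^{-DW}|\Delta|$.

On the other hand, replace each $\psi^\beta$ by its Taylor polynomial of degree less than $r$ at the center of the cube. These polynomials lie in a space of dimension at most $r^\nu\le W/2$. If $C_0\ge4D$, the matrix defining $\Delta'$ therefore differs by $O(N^{-4D})$ from a bounded matrix of rank at most $W/2$. Thus $|\Delta'|\le CN^{-2DW}$, which forces $\Delta=0$ for large $N$.

So the integer matrix $(\xi_j^\beta)$, with $j$ running over a whole group, has rank less than $W$. This is trivially true for groups with fewer than $W$ elements as well. By Cramer's rule there is a nonzero polynomial $Q$ of degree at most $D$, with integer coefficients of size $O(N^{DW})$, which vanishes at all $\xi_j$ of the group.

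For each such $j$, some partial derivative $R$ of $Q$, possibly $Q$ itself, satisfies
\begin{equation}\label{nonsing}
R(\xi_j)=0,\qquad\nabla R(\xi_j)\ne0.
\end{equation}
Splitting each group into at most $W$ parts, we may assume that $R$ is the same throughout the group.

\smallskip
{\em Step 2: transversality.} Fix a group and let $G=R\circ\Phi^{-1}$, that is, $G(t,y)=R(Nt,x+Nt\om-y)$. Then
\[
\partial_tG(\Phi(\xi_j))=N\,\nabla R(\xi_j)\cdot(1,\om).
\]
By \eqref{nonsing}, $\nabla R(\xi_j)$ is a nonzero integer vector of size at most $N^C$. In view of \eqref{Dio} there is $C_1\ge1$, independent of $C_0$, such that
\[
|\partial_tG(\Phi(\xi_j))|\ge N^{-C_1},\qquad\|G\|_{C^2([-1,2]^{\nu+1})}\le N^{C_1}.
\]
Let $C_0\ge10C_1$. Then $|G(j/N,z_j)|\le CN^{-9C_1}$, while $|\partial_tG(t,z_j)|\ge\frac12N^{-C_1}$ for $|t-j/N|\le N^{-3C_1}$. So $G(\cdot,z_j)$ has a simple zero in this interval. It follows that $\Phi(\xi_j)$ lies within $2N^{-3}$ of the set
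\[
X=\{(t,z)\in[-1,2]\times Z:\ G(t,z)=0,\ \partial_tG(t,z)\ne0\}.
\]
The projection $X\to Z$ has finite fibers, whence $\dim X\le\nu-1$. By the Yomdin--Gromov lemma with $r=1$, the set $X$ can be covered by $CB^C\eta^{-(\nu-1)}$ balls of radius $\eta$, for any $0<\eta<1$. By \eqref{latsep}, the group has at most $CB^CN^{(\nu-1)(\frac1{\nu+1}+\eps)}$ elements. Multiply by the number of groups and rename $\eps$.
\end{proof}

\section{The Large Deviation Estimates}\label{sec:LDT}

In this section and the next, $d\ge2$ and $\la_1(A_0)>\la_2(A_0)$. Multiplying by a constant, we arrange that
\[
\la_1(A_0)=0,\qquad\la_2(A_0)<-100h
\]
for some $h>0$, which stays fixed. Constants, and the meaning of ``large'', never depend on the choice of $A$ in the neighborhood under discussion. By \eqref{UB} and Lemma~\ref{lem:DK} there is a ball $\cU$ around $A_0$ such that for $A\in\cU$ and large $n$
\begin{gather}
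\|A^{(n)}_x\|\le e^{hn},\qquad\|\Lambda^2A^{(n)}_x\|\le e^{-100hn}\qquad\forall\;x\in\T^\nu,\label{upper}\\
L_n(A)\ge-h/4,\qquad\big|\{x:\|A^{(n)}_x\|\le e^{-hn/2}\}\big|\le\exp(-n^b).\label{lower}
\end{gather}
The function $n^{-1}\log\|A^{(n)}_z\|$ is bounded above on the strip and is at least $-h/4$ at some real point. Lemma~\ref{lem:Cartan} therefore gives
\begin{equation}\label{L2}
\big\|\,n^{-1}\log\|A^{(n)}_x\|\,\big\|_{L^2(\T^\nu)}\le C.
\end{equation}
We shall estimate the sets
\[
\cB_n=\cB_n(A):=\{x\in\T^\nu:\|A^{(n)}_x\|\le e^{-hn}\}.
\]

For one frequency we bound a negative moment. The idea of sharing the Riesz mass among many translates comes from \cite{GS2}, and that of measuring it by the acceleration from \cite{HS}.

\begin{prop}\label{prop:LDT1}
Let $\nu=1$, $\eps>0$, and $0<\alpha<1$ with $\alpha\,\fm_1(A_0)<1$. For all $A$ near $A_0$ and all large $n$,
\[
\int_\T\|A^{(n)}_x\|^{-\alpha}\,dx\le e^{\eps n}.
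\]
\end{prop}

\begin{proof}
Choose $m>\fm_1(A_0)$ and an integer $q\ge2$ such that $m':=mq/(q-1)$ satisfies $\alpha m'<1$. Put $N=qn$, $r=N^{-2}$ and $\eta=\eps/(10q)$. Let $U(z)=\log\|A^{(N)}_z\|$, and let $\mu=\Delta U/2\pi$ be its Riesz measure on the cylinder $\{z\in\C/\Z:|\mathrm{Im}\,z|<\rho\}$.

We first bound the mass near the real axis. The function $\varphi(y)=\int_\T U(x+iy)\,dx$ is convex, and $\varphi''/2\pi$ is the image of $\mu$ under $z\mapsto\mathrm{Im}\,z$. Fix $0<y_0<\rho$ with
\[
\la_1(A_0(\cdot+iy_0))+\la_1(A_0(\cdot-iy_0))<2\pi my_0.
\]
Apply \eqref{UB} on the lines $\mathrm{Im}\,z=\pm y_0$, and note that $\varphi(0)\ge N\la_1(A)$ with $\la_1(A)\to0$ as $A\to A_0$. By convexity we obtain, for $A$ near $A_0$ and large $N$,
\begin{equation}\label{mass}
\mu(\{|\mathrm{Im}\,z|\le r\})\le\frac{\varphi(y_0)+\varphi(-y_0)-2\varphi(0)}{2\pi(y_0-r)}\le mN.
\end{equation}

By \eqref{UB}, applied to the co-cycles $A(\cdot+iy)$, we may assume that $U\le\eta N$ for $|\mathrm{Im}\,z|\le2r$. By Lemma~\ref{lem:DK} we may also assume that every $x\in\T$ is within $r/2$ of a point where $U\ge-\eta N$. The Poisson kernel of the disk $|z-x|<r$ at such a point is at least $1/3$. Hence the mean of the nonnegative superharmonic function $\eta N-U$ over the circle $|z-x|=r$ is at most $6\eta N$. Jensen's formula yields
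\[
-U(x)\le5\eta N+\int\log^+\frac r{|x-\zeta|}\,\mu(d\zeta)\qquad\forall\;x\in\T.
\]
For $0\le k<N-n$, the product $A^{(N)}_{x-k\om}$ contains $A^{(n)}_x$ as a factor. So \eqref{UB} gives $U(x-k\om)\le\log\|A^{(n)}_x\|+2\eta N$. Averaging over $k$, we find
\begin{equation}\label{pot}
-\log\|A^{(n)}_x\|\le7\eta N+V(x),\qquad V(x):=\int\log^+\frac r{|x-\zeta|}\,\tilde\mu(d\zeta).
\end{equation}
Here $\tilde\mu$ is the average of the translates by $k\om$ of the restriction of $\mu$ to $|\mathrm{Im}\,\zeta|\le r$.

Let $I\subset\T$ be an interval of length $r$, and let $D$ be the concentric disk of radius $2r$. Only $\tilde\mu|_D$ contributes to $V$ on $I$. The disks $D-k\om$ are disjoint by \eqref{sep}, so \eqref{mass} gives $\tau:=\tilde\mu(D)\le mN/(N-n)=m'$. If $\tau=0$, then $V=0$ on $I$. Otherwise Jensen's inequality and $\alpha m'<1$ imply
\[
\int_Ie^{\alpha V(x)}\,dx\le\frac1\tau\int_D\int_I\max\Big(1,\frac r{|x-\zeta|}\Big)^{\alpha m'}dx\,\tilde\mu(d\zeta)\le Cr.
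\]
Summing over $I$ and using \eqref{pot}, we bound the moment by $Ce^{7\eta N}\le e^{\eps n}$.
\end{proof}

For several frequencies we combine a count of the bad sites with Cartan's estimate. This scheme is due to Bourgain, Goldstein and Schlag \cite{BGS} in the setting of Green's functions, see also \cite{Bou}.

\begin{prop}\label{prop:LDT2}
Let $\nu\ge2$, $0<\sigma<\frac2{\nu+1}$ and $\delta>0$. For all $A\in\cU$ and all large $N$,
\[
\big|\big\{x\in\T^\nu:\big|N^{-1}\log\|A^{(N)}_x\|-L_N(A)\big|>\delta\big\}\big|\le\exp(-N^\sigma).
\]
\end{prop}

\begin{proof}
Fix $\eps>0$ with $\sigma+3\eps<\frac2{\nu+1}$, and set
\[
n=\lceil(\log N)^{2/b}\rceil,\qquad\ell=n^{\lceil2/b\rceil},\qquad r=e^{-C_1n}.
\]
By Cauchy's estimates we can choose $C_1$ so that
\begin{equation}\label{pert}
\|A^{(n')}_z-A^{(n')}_x\|\le e^{-200hn}\quad\text{for }n'\in\{n,2n\},\ x\in\R^\nu,\ |z-x|\le4r.
\end{equation}
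Write $U(z)=\log\|A^{(N)}_z\|$. For an interval of integers $I=[j,j')$, write $A_I(z)=A^{(j'-j)}_{z+j\om}$.

\smallskip
{\em Step 1: few sites are bad.} We claim that
\begin{equation}\label{few}
\#\{0\le j<N:x+j\om\in\cB_n\cup\cB_{2n}\}\le N^{\frac{\nu-1}{\nu+1}+2\eps}\qquad\forall\;x\in\T^\nu.
\end{equation}
Let $n'\in\{n,2n\}$. The squared Hilbert--Schmidt norm of $A^{(n')}_x$ extends holomorphically to the strip, where it is bounded by $e^{Cn}$. Truncating its Chebyshev expansion, we approximate it on $[-1,2]^\nu$ to within $e^{-2hn'}$ by a real polynomial $P_0$ of degree at most $Cn$. Let $P=P_0-(d+2)e^{-2hn'}$.

In this cube, $P<0$ on $\cB_{n'}$, while $P(x)\le0$ implies $\|A^{(n')}_x\|\le e^{-hn'/2}$. By \eqref{lower}, the part of the cube where $P\le0$ has measure at most $3^\nu\exp(-(\log N)^2)$. For large $N$, every point of $\cB_{n'}\cap[0,1)^\nu$ is therefore within $N^{-C_0}$ of a point where $P>0$, and hence of a zero of $P$. Now \eqref{few} follows from Proposition~\ref{prop:count}.

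\smallskip
{\em Step 2: good centers.} Divide $[0,N)$ into consecutive blocks of length $\ell$, except that the last one has length in $[\ell,2\ell)$. Call $x_*\in\T^\nu$ {\em good} if
\[
|U(x_*)-NL_N(A)|\le N^{1-a}\quad\text{and}\quad\|A_I(x_*)\|>e^{-h|I|}
\]
whenever $I$ is a block or the union of two adjacent blocks. By Lemma~\ref{lem:DK} and \eqref{lower}, the points which are not good have measure at most $e^{-N^b}+2Ne^{-n^2}=o(r^\nu)$. So the good points are $r$-dense. Taking a maximal $r$-separated set of them, we cover $\T^\nu$ by $Cr^{-\nu}$ balls of radius $2r$ with good centers.

\smallskip
{\em Step 3: an upper bound near a good center.} We claim that for good $x_*$
\begin{equation}\label{osc}
U(z)\le U(x_*)+H\quad\text{for all complex }|z-x_*|\le4r,\qquad H:=N^{\frac{\nu-1}{\nu+1}+3\eps}.
\end{equation}
Call a block {\em singular} if it is the last one, or if it contains some $j$ with $x_*+j\om\in\cB_n\cup\cB_{2n}$. Let $K$ be the number of singular blocks. The other blocks form at most $K$ maximal runs. The runs and the singular blocks together form a partition $\mathcal P$ of $[0,N)$ into at most $2K$ intervals.

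At $x_*$, the matrices of {\em all} blocks satisfy the hypotheses of the AP with $\mu=e^{80h\ell}$ and $\varrho_j\ge e^{-6h\ell}$. This follows from \eqref{upper} and the definition of a good point. Apply \eqref{AP} to the whole product and to each run, and subtract. Only the terms $\log\varrho_j$ at the junctions of $\mathcal P$ remain, so
\begin{equation}\label{add}
\sum_{I\in\mathcal P}\log\|A_I(x_*)\|\le U(x_*)+12hK\ell+1.
\end{equation}

Now let $|z-x_*|\le4r$. If $I$ is a singular block, we use the trivial bound
\[
\log\|A_I(z)\|\le C\ell\le\log\|A_I(x_*)\|+C'\ell.
\]
If $I$ is a run, cut it into intervals of length $n$. By \eqref{upper}, \eqref{pert} and the definition of a run, the AP with $\mu=e^{80hn}$ applies to the resulting factors both at $x_*$ and at $z$. By \eqref{pert}, corresponding terms of the two expansions differ by $O(e^{-198hn})$. Since $n\ge(\log N)^2$,
\[
\big|\log\|A_I(z)\|-\log\|A_I(x_*)\|\big|\le CNe^{-40hn}\le1.
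\]
These bounds and \eqref{add} give
\[
U(z)\le\sum_{I\in\mathcal P}\log\|A_I(z)\|\le U(x_*)+CK\ell.
\]
Since $\ell\le(\log N)^C$, the claim \eqref{osc} follows from \eqref{few}.

\smallskip
{\em Step 4: conclusion.} On each ball of the cover we have $U\le NL_N+N^{1-a}+H\le N(L_N+\delta)$. By \eqref{osc} and Lemma~\ref{lem:Cartan}, the part of the ball where $U<N(L_N-\delta)$ has measure at most $Cr^\nu\exp(-c\delta N/H)$. Sum over the balls, and note that $N/H=N^{\frac2{\nu+1}-3\eps}$.
\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

We begin with the two-scale formula of \cite{GS}, in the form that we need.

\begin{lem}\label{lem:two}
Let $0<\sigma\le1$ and $c_0>0$. Suppose that $|\cB_n(A)|\le\exp(-c_0n^\sigma)$ for all large $n$ and all $A$ in a subset of $\cU$. Put $c_1=\min(c_0,h)/30$. Then for these $A$, and all large $n$ which are powers of $2$,
\begin{equation}\label{two}
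|\la_1(A)-2L_{2n}(A)+L_n(A)|\le\exp(-c_1n^\sigma).
\end{equation}
\end{lem}

\begin{proof}
Let $2\le k\le2\exp(3c_1n^\sigma)$. By \eqref{upper}, the AP with $\mu=e^{80hn}$ applies to the matrices $A^{(n)}_{x+jn\om}$, $0\le j<k$, unless some $x+jn\om$ lies in $\cB_n\cup\cB_{2n}$. This excludes a set of measure at most $2k\exp(-c_0n^\sigma)\le Ck^{-2}$. Integrate \eqref{AP}, using \eqref{L2} and Cauchy--Schwarz on the excluded set, and divide by $kn$. The result is
\begin{equation}\label{kn}
|L_{kn}-2L_{2n}+L_n|\le C/k.
\end{equation}
Let $N$ be a large power of $2$. Choose a power of $2$, say $n'$, in $[\sqrt N,2\sqrt N)$, and apply \eqref{kn} at scale $n'$ with $k=N/n'$ and $k=2N/n'$. This gives $|L_{2N}-L_N|\le CN^{-1/2}$, and by summation $|L_N-\la_1|\le CN^{-1/2}$. Finally, take $N=kn$ in this bound and in \eqref{kn}, where $k$ is the largest admissible power of $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
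The map $A\mapsto\Lambda^pA$ is locally Lipschitz in both norms. The top exponent of $\Lambda^pA$ is $\Sigma_p(A)$, and at $A_0$ it is simple. So we may assume that $p=1$. After adding a zero row and column if $d=1$, and normalizing, we are in the setting of Section~\ref{sec:LDT}.

Write $\delta=\|A-B\|_0>0$. By shrinking the neighborhood we can make $\delta$ as small as we wish. Given $\eps>0$, telescoping and \eqref{UB} give $\|A^{(n)}_x-B^{(n)}_x\|\le\delta e^{\eps n}$ for $A,B$ near $A_0$ and large $n$. Hence
\begin{equation}\label{tele}
\log\|B^{(n)}_x\|-\log\|A^{(n)}_x\|\le\log\Big(1+\frac{\delta e^{\eps n}}{\|A^{(n)}_x\|}\Big)
\end{equation}
almost everywhere. The same holds with $A$ and $B$ interchanged.

(i) Choose $\alpha'\in(\alpha,1)$ with $\alpha'\fm_1(A_0)<1$, and let $\eps<\alpha'h/2$. Proposition~\ref{prop:LDT1} and Chebyshev's inequality give $|\cB_n|\le e^{-\alpha'hn/2}$. So \eqref{two} holds with $\sigma=1$ and with $c_1$ {\em independent of $\eps$}. Since $\log(1+s)\le s^{\alpha'}/\alpha'$, Proposition~\ref{prop:LDT1} and \eqref{tele} also give
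\[
|L_n(A)-L_n(B)|\le C\delta^{\alpha'}e^{2\eps n}.
\]
Let $n$ be the power of $2$ with $|\log\delta|\le c_1n<2|\log\delta|$. Using the last bound at the scales $n$ and $2n$, we obtain from \eqref{two}
\[
|\la_1(A)-\la_1(B)|\le2\delta+C\delta^{\alpha'-8\eps/c_1}.
\]
This is at most $C\delta^\alpha$ if $\eps$ is small.

(ii) Choose $\sigma<\sigma'<\frac2{\nu+1}$. Proposition~\ref{prop:LDT2} and \eqref{lower} give $|\cB_n|\le\exp(-n^{\sigma'})$, so \eqref{two} holds with $\sigma'$. Use \eqref{tele} with $\eps=h$ outside $\cB_n$, and \eqref{L2} on $\cB_n$. This yields
\[
|L_n(A)-L_n(B)|\le\delta e^{2hn}+C\exp(-n^{\sigma'}/2).
\]
Let $n$ be the power of $2$ with $8hn\le|\log\delta|<16hn$. Then
\[
|\la_1(A)-\la_1(B)|\le3\sqrt\delta+C\exp(-c|\log\delta|^{\sigma'})\le\exp(-|\log\delta|^\sigma)
\]
for small $\delta$.
\end{proof}

\section{The proof of Theorem~\ref{thm:counter}}\label{sec:counter}

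From now on $\nu\ge2$, and we drop the normalization of Section~\ref{sec:LDT}. In both examples we first construct a co-cycle $M$ whose products are abnormally small on a set which is not too small. The next lemma turns this into a lack of regularity.

Let $M:\T^\nu\to\Mat(e,\R)$ be analytic, and let $\gamma<\la_1(M)$ be real. Let $\Sym_e$ be the space of real symmetric $e\times e$ matrices. For $t\ge0$ define a co-cycle on $\Sym_e\oplus\R$ by
\[
\widehat M_t(x)(X,s):=\big(M(x)XM(x)^T+ts\,I,\ e^{2\gamma}s+t\tr X\big).
\]
Clearly $\la_1(\widehat M_0)=2\la_1(M)$.

\begin{lem}\label{lem:gain}
Let $\delta>0$, $N\ge\max(2,8\gamma/\delta)$, and $\cD=\{x:\|M^{(N)}_x\|\le e^{(\gamma-\delta)N}\}$. Then
\[
\la_1(\widehat M_t)-\la_1(\widehat M_0)\ge\tfrac12\delta\,|\cD|\qquad\text{for }t=e^{-\delta N/2}.
\]
\end{lem}

\begin{proof}
Fix a typical $x$ and let $n\to\infty$. By the ergodic theorem and a greedy selection, $[0,n)$ contains $w\ge(|\cD|-o(1))n/N$ disjoint windows $[j,j+N)$ with $x+j\om\in\cD$. Let $M_J$ be the products of $M$ over the $w+1$ complementary intervals $J$, some of which may be empty. Then
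\[
\|M^{(n)}_x\|^2\le e^{2(\gamma-\delta)Nw}\prod_J\|M_J\|^2 .
\]
The map $\widehat M_t(x)$ is the sum of four maps between the two summands of $\Sym_e\oplus\R$, and each of them preserves the cone $\{X\ge0,\ s\ge0\}$. Expand $(\widehat M_t)^{(n)}_x(I,0)$ accordingly, and keep a single term. This term stays in $\Sym_e$ outside the windows. It passes to $\R$ at the first step of each window and returns at the last step. The trace of its first component is at least
\[
\big(t^2e^{2\gamma(N-2)}\big)^w\prod_J\|M_J\|^2\ge e^{(\delta N-4\gamma)w}\|M^{(n)}_x\|^2\ge e^{\delta Nw/2}\|M^{(n)}_x\|^2.
\]
All other terms contribute a nonnegative trace. Take logarithms and divide by $n$.
\end{proof}

For the first example, $M=f$ is a scalar function which vanishes on an ellipsoid containing many points of one orbit. These points are found by a variant of the hyperplane construction in \cite{L+}, using lattice points on spheres.

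\begin{proof}[Proof of Theorem~\ref{thm:counter}(i)]
Let $\cQ$ be the open set of quadratic forms on $\R^\nu$ with $9|x|^2<Q(x)<16|x|^2$ for $x\ne0$. For $Q\in\cQ$ put
\[
f_Q(x):=\prod_{m\in\Z^\nu}\big(1-e^{1-Q(x+m)}\big).
\]
This function is entire and periodic, it is real on $\R^\nu$, and it depends continuously on $Q$. It is nonzero at the origin and vanishes on the ellipsoid $\{Q=1\}$. That ellipsoid lies in $|x|<1/3$, so it embeds in $\T^\nu$. There is $C_*\ge1$ with $|f_Q|,|\nabla f_Q|\le C_*$ on $\R^\nu$ for all $Q\in\cQ$. Define
\[
r_k(N)=\exp(-N/k)\ \text{ if }\nu=2,\qquad r_k(N)=\exp\big(-N^{\frac3{\nu+1}+\frac1k}\big)\ \text{ if }\nu\ge3 .
\]
Let $\cO_k$ be the set of $Q\in\cQ$ for which there are $N\ge k$ and a closed ball of radius $r_k(N)$ on which
\begin{equation}\label{small}
\prod_{j=0}^{N-1}|f_Q(x+j\om)|<e^{-kN}.
\end{equation}
The set $\cO_k$ is open. We claim that it is dense.

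Let $Q_0\in\cQ$, and let $e_1,\dots,e_\nu$ be a $Q_0$-orthonormal basis. Take $R\ge1$, and let $T$ be the number of $a\in\Z^\nu$ with $|a|=R$. Given $J$, choose $u_i\in\R^\nu$ as close as possible to $e_i/R$, subject to $u_i\equiv j_i\om\pmod{\Z^\nu}$ for some $0\le j_i\le J$. Let $Q$ be the form for which the vectors $Ru_i$ are orthonormal. It is well defined and close to $Q_0$ when all $|Ru_i-e_i|$ are small.

The $T$ points $\sum a_iu_i$ with $|a|=R$ lie on $\{Q=1\}$. They are congruent to $j\om$ for distinct integers $j$ with $|j|\le\nu RJ$. Put $N=\lceil3\nu RJ\rceil$ and $x_0=-\lfloor\nu RJ\rfloor\om$. Then at least $T$ factors in \eqref{small} vanish at $x_0$, so the product is at most $C_*^Nr^T$ for $|x-x_0|\le r$. Thus $Q\in\cO_k$ provided that $N\ge k$ and
\begin{equation}\label{need}
T\,|\log r_k(N)|>(k+\log C_*)N.
\end{equation}

If $\nu=2$, fix $R$ with $T>k(k+\log C_*)$. This is possible because $R^2=5^l$ gives $T=4(l+1)$. Then \eqref{need} holds, and $Q\to Q_0$ as $J\to\infty$.

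If $\nu\ge3$, the pigeonhole principle provides arbitrarily large $R$ with $T\ge cR^{\nu-2}$. Take $J=\lceil R^{\nu+\eps}\rceil$. Then $Q\to Q_0$ as $R\to\infty$, by \eqref{dense}. Moreover $T\ge cN^{\frac{\nu-2}{\nu+1+\eps}}$, which gives \eqref{need} for small $\eps$ and large $R$. This proves the claim.

By Baire's theorem there is $Q\in\bigcap_k\cO_k$. Let $M=f=f_Q$, $\gamma=\int\log|f|-1$ and $\delta=1$. Then $\widehat M_t$ is the matrix $A_t$ of the theorem, with $c=e^{2\gamma}$, and $\la_1(A_0)-\la_2(A_0)=2$. For each large $k$, \eqref{small} and Lemma~\ref{lem:gain} give $N\ge k$ such that
\[
\la_1(A_t)-\la_1(A_0)\ge c(\nu)\,r_k(N)^\nu,\qquad t=e^{-N/2}.
\]
Here $r_k(N)^\nu$ equals $t^{4/k}$ if $\nu=2$, and $\exp\big(-\nu(2|\log t|)^{\frac3{\nu+1}+\frac1k}\big)$ if $\nu\ge3$. Letting $k\to\infty$ proves both assertions.
\end{proof}

An invertible co-cycle has no zeros. Their role will be played by points at which one vector is contracted in both directions of time. For an $SL(2,\R)$ co-cycle write $M^{(-n)}_y=(M^{(n)}_{y-n\om})^{-1}$. We start from the almost Mathieu co-cycle in the first variable,
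\[
M_*(x)=\begin{pmatrix}E_*-4\cos2\pi x_1&-1\\1&0\end{pmatrix},\qquad x\in\T^\nu .
\]
By Herman's bound \cite{H}, $\la:=\la_1(M_*)\ge\log2$. By \eqref{Dio}, $\|j\om_1\|\ge c|j|^{-\nu-1}$ for $j\ne0$. For such frequencies, Jitomirskaya \cite{J} proved that the almost Mathieu operator with this coupling has exponentially decaying eigenfunctions for almost every phase. So we can fix $E_*\in\R$, $\theta\in\T$, a unit vector $v_*\in\R^2$ and $0<c_0\le\la/4$ such that
\begin{equation}\label{eigen}
|(M_*)^{(\pm K)}_z\,v_*|\le e^{-2c_0K}\qquad\text{for all large $K$ and all $z\in\{\theta\}\times\T^{\nu-1}$.}
\end{equation}
Call $y\in\T^\nu$ {\em $K$-resonant} for $M$ if some unit vector $v\in\R^2$ satisfies $|M^{(\pm K)}_yv|\le e^{-c_0K}$ for both signs. Since $\nu\ge2$, we can fix exponents
\[
\frac1\nu<s_0<s<\sigma<\frac2{\nu+1},\qquad\frac1\sigma<\chi<\frac1s .
\]
By \eqref{UB}, Lemma~\ref{lem:DK} and Proposition~\ref{prop:LDT2}, there is a ball $\cU_*\subset\cA$ around $M_*$ on which $\la_1(M)>0.99\la$ and
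\begin{equation}\label{near}
\|M^{(n)}_x\|\le Ce^{1.01\la n}\quad(n\ge0),\qquad\big|\{x:\|M^{(n)}_x\|<e^{\la n/2}\}\big|\le e^{-n^\sigma}\quad(n\text{ large}).
\end{equation}

The next lemma deepens many resonances at once. Steering directions by small rotations is a device of Ma\~n\'e and Bochi \cite{Bo}. Inductive constructions of resonances for smooth co-cycles appear in Wang and You \cite{WY}. Here the perturbation has to be analytic, and it is the inequality $s<\sigma$ that makes this possible.

\begin{lem}\label{lem:deepen}
Let $K$ be large and $K'=\lceil K^\chi\rceil$. Let $M\in\cU_*$ be an $SL(2,\R)$ co-cycle for which $y_1,\dots,y_T$ are $K$-resonant. Suppose that the points $y_i+j\om$, with $1\le i\le T$ and $-K'\le j<K'$, are $(K')^{-s}$-separated. Then there is an $SL(2,\R)$ co-cycle $M'\in\cA$ with $\|M'-M\|_\rho\le e^{-c_0K/2}$ for which $y_1,\dots,y_T$ are $K'$-resonant.
\end{lem}

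\begin{proof}
Put $\eta=e^{-c_0K}$ and $n=K'-K$. We first modify the matrices along the orbit of one point $y=y_i$. Let $v$ be its resonant vector. Since $\chi\sigma>1$, we have $e^{-n^\sigma}=o(\eta^\nu)$. By \eqref{near} there is $y'$ within $\eta$ of $y+K\om$ such that $G_+:=M^{(n)}_{y'}$ has norm at least $e^{\la n/2}$. Let $w$ be a unit vector with $|G_+w|=\|G_+\|^{-1}$.

Let $P_\pm=M^{(\pm K)}_y$. As $\det P_+=1$ and $|P_+v|\le\eta$, we have $|P_+v^\perp|\ge\eta^{-1}$. Hence for $|\tau|\ge\eta$ the line through $P_+(v+\tau v^\perp)$ makes an angle $O(\eta)$ with the line through $P_+v^\perp$. Every line is therefore within an angle $O(\eta)$ of the line through $P_+(v+\tau v^\perp)$ for some $|\tau|\le\eta$. So there are a unit vector $v_+=v+O(\eta)$ and a rotation $R_+=I+O(\eta)$ such that $R_+P_+v_+$ is parallel to $w$. Then
\[
|G_+R_+P_+v_+|\le\|P_+\|\,e^{-\la n/2}\le e^{-c_0K'},
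\]
because $K=o(K')$ and $c_0\le\la/4$.

The same argument in backward time gives $G_-=M^{(-n)}_{y''}$, with $y''$ within $\eta$ of $y-K\om$, as well as $R_-=I+O(\eta)$ and a unit vector $v_-=v+O(\eta)$, such that $|G_-R_-P_-v_-|\le e^{-c_0K'}$. Let $R_0=I+O(\eta)$ be the rotation with $R_0v_-=v_+$. Absorbing the rotations into adjacent factors, we can write
\[
G_+R_+P_+R_0=g_{K'-1}\cdots g_0,\qquad G_-R_-P_-=(g_{-1}\cdots g_{-K'})^{-1},
\]
where $g_j=M(y_i+j\om)\exp X_{i,j}$ and the $X_{i,j}=O(\eta)$ are real and traceless. Both products map $v_-$ to vectors of length at most $e^{-c_0K'}$.

It remains to interpolate. The real trigonometric polynomial
\[
F(x)=\prod_{l=1}^\nu\Big(\frac{\sin\pi Dx_l}{D\sin\pi x_l}\Big)^{2\nu}
\]
satisfies $F(0)=1$, $0\le F(x)\le C(D\|x\|)^{-2\nu}$ and $\|F\|_\rho\le e^{CD}$. Let $S$ be the set of all points $y_i+j\om$, and take $D=\lceil C'(K')^s\rceil$ with $C'$ large. By the separation hypothesis, $\#S\le CD^\nu$, and the off-diagonal entries in each row of $(F(x-x'))_{x,x'\in S}$ sum to at most $1/2$. The inverse of this matrix thus has norm at most $2$ on $\ell^\infty(S)$.

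Consequently there is a real traceless matrix function $X$, a linear combination of translates of $F$, with $X(y_i+j\om)=X_{i,j}$ and $\|X\|_\rho\le\eta\exp(C(K')^s)$. Since $\chi s<1$, we have $(K')^s=o(K)$. So $M'=Me^X$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}(ii)]
Let $\eps>0$ be small in terms of $\nu,s_0,s$, and fix $T\ge1$. We first find $z_1,\dots,z_T\in\{\theta\}\times\T^{\nu-1}$ and $c_T>0$ with
\begin{equation}\label{inhom}
\|z_i-z_{i'}+j\om\|\ge c_T(1+|j|)^{-s_0}\qquad\forall\;i\ne i',\ j\in\Z.
\end{equation}
By \eqref{sep}, at most $CJ^{(\nu-1)(\frac1\nu+\eps)}$ of the points $j\om$ with $|j|\le J$ lie in the slab $\|x_1\|\le J^{-s_0}$. So the set of $\beta\in\T^{\nu-1}$ with $\|(0,\beta)+j\om\|\le J^{-s_0}$ for some $|j|\le J$ has measure at most $CJ^{-(\nu-1)(s_0-\frac1\nu-\eps)}$. This is summable over $J=2^l$. By Borel--Cantelli, almost every choice of the $z_i$ satisfies \eqref{inhom}.

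Let $K_0$ be large in terms of $T$ and $c_T$, and put $K_{l+1}=\lceil K_l^\chi\rceil$. Let $K=K_m$ with $m$ large, and $N=3KT$. By \eqref{dense} there are integers $j_i\in[(3i-2)K,(3i-1)K]$ such that $y_i:=j_i\om$ satisfies
\[
\|y_i-z_i\|\le CK^{-\frac1\nu+\eps}.
\]
The window $[j_i-K,j_i+K)$ lies in $[3(i-1)K,3iK)$. By \eqref{eigen} and continuity, the $y_i$ are $K_0$-resonant for $M_*$ if $m$ is large.

We check the separation hypothesis of Lemma~\ref{lem:deepen} for $K'=K_l$, $1\le l\le m$. Suppose first that $K^{-\frac1\nu+2\eps}\le(K')^{-s_0}$. Then $\|y_i-z_i\|\le CK^{-\eps}(K')^{-s_0}$. By \eqref{inhom} and \eqref{sep}, the separation is at least $c_T'(K')^{-s_0}\ge(K')^{-s}$. In the opposite case we use that the points in question are $j\om$ for distinct $j\in[0,N)$. By \eqref{sep}, their separation is at least
\[
cN^{-\frac1\nu-\eps}\ge c_T'(K')^{-s_0\frac{1+\nu\eps}{1-2\nu\eps}}\ge(K')^{-s}.
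\]

We may assume that $\sum_le^{-c_0K_l/2}$ is smaller than both $1/T$ and the radius of $\cU_*$. Applying Lemma~\ref{lem:deepen} $m$ times, we obtain an $SL(2,\R)$ co-cycle $M=M_T\in\cU_*$, with $\|M_T-M_*\|_\rho<1/T$, for which all $y_i$ are $K$-resonant.

Let $P_\pm=M^{(\pm K)}_{y_i}$, and let $v$ be the resonant vector. Insert $I=vv^T+v^\perp(v^\perp)^T$ between the two factors of $M^{(2K)}_{y_i-K\om}=P_+P_-^{-1}$. Since $\det P_-=1$, we have $|(P_-^{-1})^Tv^\perp|=|P_-v|$, and therefore
\[
\|M^{(2K)}_{y_i-K\om}\|\le|P_+v|\,\|P_-\|+\|P_+\|\,|P_-v|\le Ce^{1.01\la K}.
\]
Using \eqref{near} for the remaining $K$ factors, we get $\|M^{(3K)}_{3(i-1)K\om}\|\le Ce^{2.02\la K}$ for $1\le i\le T$. If the base point is moved by at most $e^{-C_1K}$, these norms stay below $e^{2.1\la K}$. Here $C_1$ depends on $\cU_*$, but not on $T$. Multiplying over $i$, we conclude that
\begin{equation}\label{dip}
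\big|\{x:\|(M_T)^{(N)}_x\|\le e^{0.7\la N}\}\big|\ge c\,e^{-\nu C_1K}=c\exp\Big(-\frac{\nu C_1}{3T}N\Big).
\end{equation}
Since $\la_1(M_T)>0.99\la$, no exponential large deviation estimate holds uniformly near $M_*$.

Now apply Lemma~\ref{lem:gain} with $\gamma=0.9\la$ and $\delta=0.2\la$. The corresponding values $t_T=e^{-0.1\la N}$ tend to $0$ as $T\to\infty$, and
\begin{equation}\label{final}
\la_1\big((\widehat{M_T})_{t_T}\big)-\la_1\big((\widehat{M_T})_0\big)\ge c\,t_T^{\,C/T},
\end{equation}
with $c,C$ independent of $T$. Let
\[
\cE=\big(\{M_*\}\cup\{M_T:T\ge T_0\}\big)\times[0,t_0],
\]
with the metric $\|M-M'\|_\rho+|t-t'|$. This space is compact. For $E=(M,t)$ put $A(\cdot,E)=\widehat M_t$. This co-cycle acts on $\Sym_2\oplus\R\cong\R^4$ and is Lipschitz in $E$.

At $E=(M_*,0)$ it is invertible at every $x\in\T^\nu$, and its exponents are $2\la$, $1.8\la$, $0$ and $-2\la$. Take $T_0$ large and $t_0$ small. Then it is invertible for all $E\in\cE$, and by Lemma~\ref{lem:DK} its exponents remain distinct. By \eqref{final}, $\la_1$ is not H\"older continuous on $\cE$ with any exponent.
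\end{proof}

\end{document}
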